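\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Step}{\textsc{Step}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Flips Connect All Non-Crossing Perfect Matchings\\ of a Planar Point Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A flip replaces two edges of a non-crossing perfect matching by two other edges so that the matching remains non-crossing. We prove that, on every set of $2n$ points in general position in the plane, any two non-crossing perfect matchings are connected by flips. This answers a question of Houle, Hurtado, Noy and Rivera-Campo from 2005. The proof also gives an algorithm that lists all such matchings with polynomial delay and polynomial space.
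\end{abstract}

\section{Introduction}

\paragraph{Basic notation.}
Let $P$ be a set of $2n$ points in the plane, no three of them collinear. By a \emph{matching} of $P$ we always mean a set of $n$ pairwise disjoint segments, its \emph{edges}, whose endpoints are the points of $P$. A matching always exists: sort the points in a generic direction and join consecutive pairs. We write $\CH(X)$ for the convex hull of a set $X$, and we call $X$ \emph{even} if $|X|$ is even.

Two matchings differ by a \emph{flip} if they have exactly $n-2$ edges in common. The two removed edges and the two inserted edges then form a non-crossing $4$-cycle. The \emph{flip graph} $\G(P)$ has a vertex for each matching of $P$ and an edge for each flip. No smaller change of a matching is possible, and the basic question is whether these smallest changes suffice to reach every matching.

\paragraph{The main result.}
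We show that they do.

\begin{theorem}[Connectivity of the flip graph]\label{thm:main}
For every set $P$ of $2n$ points in general position in the plane, $\G(P)$ is connected.
\end{theorem}

The proof assigns a signature to each matching. Starting from the edge at a fixed hull vertex, we extend edges by rays, extend in turn the edges that these rays hit, and record the lengths of the rays. A counting argument finds a place where flips can increase the signature lexicographically, unless the matching already contains a prescribed hull edge. Induction then applies to the remaining points.

The same construction has an algorithmic consequence.

\begin{theorem}[Enumeration]\label{thm:enum}
Given $2n$ points in general position with rational coordinates, all their matchings can be listed, each exactly once, with polynomial delay and polynomial space.
\end{theorem}

\paragraph{Related work.}
Hernando, Hurtado and Noy~\cite{HHN} proved that $\G(P)$ is connected, with diameter $n-1$, when $P$ is in convex position. For general position, Houle, Hurtado, Noy and Rivera-Campo~\cite{HHNR} proved connectivity under exchanges along non-crossing alternating cycles of \emph{unbounded} length. They asked whether length~$4$, or any other constant length, is enough. Theorem~\ref{thm:main} answers this with the smallest possible constant. The connectivity of $\G(P)$ is listed as open by Binucci, Montecchiani, Perz and Tappini~\cite{BMPT}, who showed that computing flip distances is NP-hard when collinear points are allowed, and in 2026 by Dorfer~\cite{Dorfer}. The latter points out that there was no published proof even that every matching admits a flip.

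More is known when a step may change many edges. Two matchings are \emph{compatible} if their union is non-crossing, and $O(\log n)$ compatible steps connect any two matchings~\cite{Compatible}. For red--blue matchings, compatible steps also suffice~\cite{ABLS}, and $O(n)$ of them are enough~\cite{ABHPV}. Asinowski, Miltzow and Rote~\cite{AMR} characterized the red--blue matchings that cannot be changed at all. Their work was our starting point, and it shows that Theorem~\ref{thm:main} has no red--blue analogue (Section~\ref{sec:colors}). If the number of points is odd, one can instead move the unmatched point by changing one edge at a time. The resulting graph is connected~\cite{ABPS}.

Wettstein~\cite{Wettstein} enumerated the matchings of a point set with polynomial delay. His algorithm builds a graph of exponential size, which Theorem~\ref{thm:enum} avoids.

We borrow three ideas. Extending the edges of a matching to a convex subdivision is a standard device, see~\cite{Compatible,IST}. Aloupis et al.~\cite{ABLS} measure progress by pushing the first crossing along a fixed line. Lexicographic potentials on a growing search structure are familiar from Haxell's argument for hypergraph matchings~\cite{Haxell}. The proof of Theorem~\ref{thm:main} uses no result of these papers.

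\paragraph{Outline.}
Section~\ref{sec:rays} defines the signature, and Section~\ref{sec:tee} contains the counting argument. Section~\ref{sec:moves} describes two moves that increase the signature, and Section~\ref{sec:flips} carries them out by flips. Theorem~\ref{thm:main} follows in Section~\ref{sec:summary}. Section~\ref{sec:misc} treats random matchings and colored points, Section~\ref{sec:algo} proves Theorem~\ref{thm:enum}, and Section~\ref{sec:open} lists open questions.

\section{Rays and Signatures}\label{sec:rays}

The graph $\G(P)$ depends only on the orientations of the triples of $P$. After a small perturbation we may therefore assume the following property, which is inherited by subsets:
\begin{equation}\label{eq:generic}
\text{no three lines through pairwise disjoint pairs of points of $P$ are concurrent.}
\end{equation}

Fix a vertex $u$ of $\CH(P)$. Let $v_1,\dots,v_{2n-1}$ be the other points in counterclockwise order around $u$, so that $uv_1$ and
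\[
e^*=uv_{2n-1}
\]
are the hull edges at $u$. Let $M$ be a matching. Its edge $uv_i$ at $u$ is the \emph{initial edge}. Every edge has two \emph{sides}. The left side of the initial edge, directed from $u$ to $v_i$, is its \emph{front}, and the right side is its \emph{back}. The points in front of the line $uv_i$ are exactly the $v_j$ with $j>i$.

\begin{definition}
The \emph{exploration} of $M$ is the following process. At the start, only the initial edge is \emph{discovered}, and a queue holds its endpoints $u,v_i$. As long as the queue is not empty, we perform this step:
\begin{itemize}
\item Remove the first point $a$ from the queue. Extend its edge beyond $a$ until the extension first meets an edge of $M$ or a previously drawn extension. The extension is called the \emph{ray} $\rho(a)$. If it meets nothing, it is \emph{unbounded}.
\item If $\rho(a)$ ends on an undiscovered edge, this edge becomes discovered. Its endpoints are appended to the queue in the order of their indices.
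\end{itemize}
Let $S$ be the final set of discovered edges and $m=|S|$. Let $\rho_1,\dots,\rho_{2m}$ be the rays in the order in which they are drawn, with lengths $\lambda_1,\dots,\lambda_{2m}\in(0,\infty]$. The \emph{signature} of $M$ is
\[
\sigma(M)=(i,\lambda_1,\dots,\lambda_{2m}),
\]
padded with zeros to length $2n+1$. Signatures are compared lexicographically.
\end{definition}

By general position and~\eqref{eq:generic}, a bounded ray ends either in the relative interior of an edge or in the relative interior of an earlier ray, and no two rays end at the same point. Let $\Sigma$ be the union of the discovered edges and the rays. The \emph{cells} are the components of the complement of $\Sigma$; they are open sets. A \emph{chord} of a cell $C$ is a segment between two points of $P$ whose relative interior lies in $C$. We write $P_C=P\cap C$.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
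\item[\rm(a)] Every point of $\Sigma$ lies in the relative interior of a segment contained in $\Sigma$. All cells are convex.
\item[\rm(b)] A segment between two points of $P$ in the closure of a cell $C$ is a discovered edge or a chord of $C$.
\item[\rm(c)] The points of $P_C$ are matched among themselves, and no other edge of $M$ meets $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each discovered edge is extended at both ends, and each bounded ray ends in the relative interior of a discovered edge or of a ray. Hence no cell has an angle larger than $\pi$, and (a) follows. If a segment as in (b) is not a chord, then by convexity it lies in the boundary of $C$, and thus on the line of a discovered edge. By general position it equals that edge. For (c), note that an undiscovered edge is disjoint from $\Sigma$ and therefore lies within one cell.
\end{proof}

The purpose of the signature is that removing \emph{any} discovered edge counts as progress, provided that the new edges respect the cells and the initial edge does not turn backwards.

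\begin{lemma}\label{lem:progress}
Let $M'$ be a matching each of whose edges lies in the closure of a cell of $M$. Suppose that $M'$ matches $u$ to a point $v_j$ with $j\ge i$.
\begin{enumerate}
\item[\rm(a)] If $S\subseteq M'$, then $M$ and $M'$ have the same exploration.
\item[\rm(b)] If $S\not\subseteq M'$, then $\sigma(M')>\sigma(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $j>i$, we are in case (b), and the first entry of the signature increases. So assume that the initial edge belongs to $M'$. By Lemma~\ref{lem:cells}(b), every edge of $M'$ is in $S$ or is a chord.

Suppose that the first $k-1$ steps of the two explorations agree, and that all edges discovered so far belong to both matchings. Then the $k$-th rays have the same origin and direction. The relative interior of $\rho_k$ meets no earlier ray, no edge of $S$ and no chord. Hence the $k$-th ray of $M'$ contains $\rho_k$.

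If $\rho_k$ is unbounded, ends on an earlier ray, or ends on an edge that belongs to $M'$, then the $k$-th steps agree too, and we continue. In case (a) this happens at every step.

In case (b) we eventually reach a ray $\rho_k$ that discovers an edge $t\notin M'$, at a point $\xi$. This point lies on no other edge of $S$ and on no chord. It lies on no earlier ray either, because $t$ was not discovered before. So the $k$-th ray of $M'$ continues beyond $\xi$, and $\sigma(M')>\sigma(M)$.
\end{proof}

\section{T-Configurations}\label{sec:tee}

We disregard the back of the initial edge and call the other $2m-1$ sides of discovered edges \emph{ordinary}. An ordinary side is \emph{hit} if some ray arrives from this side and ends on the edge. Otherwise it is \emph{open}. The initial edge has only one ordinary side, and every other edge of $S$ is hit by the ray that discovered it. Therefore
\begin{equation}\label{eq:oneopen}
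\text{every discovered edge has at most one open side.}
\end{equation}

\begin{definition}\label{def:tee}
Two discovered edges $pq$ and $hh'$ form a \emph{T-configuration} if
\begin{enumerate}
\item[(i)] $pq$ has an open side;
\item[(ii)] $\rho(q)$ ends on an ordinary side of $hh'$, and no other ray ends on this side;
\item[(iii)] no ray ends on $\rho(q)$.
\end{enumerate}
\end{definition}

We use the following notation, see Fig.~\ref{fig:tee}(a). The end of $\rho(q)$ is $\xi$. Of the two endpoints of $hh'$, the one on the open side of the line $pq$ is $h$. By (i)--(iii), there is a cell $C$ whose boundary contains the whole segments $p\xi$ and $\xi h$, and a cell $D$ whose boundary contains the whole segments $q\xi$ and $\xi h'$. Being convex, $C$ and $D$ lie on opposite sides of the line $pq$. Both lie on the same side of the line $hh'$ as $q$.

\begin{figure}[ht]
\centering
\newcommand{\frameT}{%
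\draw[dotted,thick] (2.5,1.5)--(2.5,0);
\fill (0,0) circle (3pt) node[below] {$h$};
\fill (7,0) circle (3pt) node[below] {$h'$};
\fill (2.5,1.5) circle (3pt) node[left] {$q$};
\fill (2.5,3.2) circle (3pt) node[above] {$p$};
\fill (3.5,0.5) circle (3pt) node[right] {$z$};
\fill (4.2,3) circle (3pt) node[above] {$w$};}
\begin{tikzpicture}[scale=0.6]
\begin{scope}
\frameT
\draw[thick] (0,0)--(7,0) (2.5,1.5)--(2.5,3.2) (3.5,0.5)--(4.2,3);
\node[below] at (2.5,0) {$\xi$};
\node at (1,1.6) {$C$}; \node at (5.6,1.6) {$D$};
\node at (3.5,-1.5) {(a)};
\end{scope}
\begin{scope}[xshift=8.5cm]
\frameT
\draw[thick] (0,0)--(3.5,0.5) (2.5,1.5)--(2.5,3.2) (7,0)--(4.2,3);
\node at (3.5,-1.5) {(b)};
\end{scope}
\begin{scope}[xshift=17cm]
\frameT
\draw[thick] (0,0)--(2.5,3.2) (2.5,1.5)--(3.5,0.5) (7,0)--(4.2,3);
\node at (3.5,-1.5) {(c)};
\end{scope}
\end{tikzpicture}
\caption{(a) A T-configuration with $P_C=\emptyset$ and $P_D=\{z,w\}$. The ray $\rho(q)$ is dotted. (b), (c) The two flips by which Lemma~\ref{lem:transfer} removes $hh'$ and $pq$.}
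\label{fig:tee}
\end{figure}

\begin{lemma}\label{lem:three}
If $m\ge2$, then at least three rays are unbounded.
\end{lemma}

\begin{proof}
Suppose that at most two are. Choose a nonzero linear function $f$ that is nonpositive on their directions. Then $f$ attains a maximum on $\Sigma$. The set where it does so is a closed subset of a line $L$. By Lemma~\ref{lem:cells}(a) it is also open in $L$, so $L\subseteq\Sigma$. Thus there are two unbounded rays, and both lie on $L$. Now the same argument applies to $-f$ and gives a line containing the same two rays. Hence $f$ is constant on $\Sigma$. All discovered edges lie on $L$, and $m=1$.
\end{proof}

\begin{lemma}\label{lem:tee}
If $m\ge2$, then there is a T-configuration.
\end{lemma}

\begin{proof}
Let $U$ be the number of open sides. Then $2m-1-U$ sides are hit. By~\eqref{eq:oneopen}, exactly $U$ edges have an open side. Give weight $1/2$ to each of the $2U$ rays of these edges, and weight $1$ to every other ray. The total weight is $2m-U$.

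Starting from any ray, pass to the ray on which it ends, and repeat this as long as possible. We always pass to an earlier ray, so we stop at a ray that is unbounded or ends on a side of a discovered edge. In the second case, this side \emph{receives} the weight of the starting ray.

No side receives the weight of an unbounded ray. By Lemma~\ref{lem:three}, the hit sides together receive at most
\[
2m-U-\tfrac32<2m-1-U .
\]
So some hit side receives less than $1$. At least one ray ends on it. Consequently it receives the weight of exactly one ray $\rho(q)$, this ray ends on it, and its weight is $1/2$. This gives (i) and (ii). The weight of a ray ending on $\rho(q)$ would go to the same side, so (iii) holds as well.
\end{proof}

\section{Improving Moves}\label{sec:moves}

\begin{definition}
A \emph{move} is one of the following two changes of $M$.
\begin{description}
\item[Absorption.] Let $pq\in S$ have an open side, let $C$ be the cell along this side, and suppose that $P_C\ne\emptyset$. Replace $pq$ and the edges on $P_C$ by a matching of $P_C\cup\{p,q\}$ that does not contain $pq$.
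\item[Transfer.] Let $pq$ and $hh'$ form a T-configuration with $P_C=\emptyset$. Replace $pq$, $hh'$ and the edges on $P_D$ by the edge $ph$ and a matching of $P_D\cup\{q,h'\}$.
\end{description}
The open side, respectively the T-configuration, is the \emph{site} of the move.
\end{definition}

\begin{lemma}\label{lem:site}
If $e^*\notin M$, then there is a site for a move.
\end{lemma}

\begin{proof}
If $m=1$, then $\Sigma$ is the line $uv_i$. The front of the initial edge is open, and the cell along it contains $v_{2n-1}$, so an absorption is possible. If $m\ge2$, take a T-configuration from Lemma~\ref{lem:tee}. It allows an absorption if $P_C\neq\emptyset$, and a transfer otherwise.
\end{proof}

\begin{lemma}\label{lem:increase}
Every move produces a matching of larger signature.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cells}(b), the inserted edges are chords of $C$ or of $D$. They do not cross each other, and by Lemma~\ref{lem:cells}(c) they cross no retained edge. So the result is a matching, and it lacks the discovered edge $pq$. In order to apply Lemma~\ref{lem:progress}(b), it remains to check that if the initial edge is removed, then the new partner of $u$ lies in front of it.

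In an absorption of the initial edge, the open side is the front, and the new partner lies in $C$.

In a transfer where $hh'$ is the initial edge, $\rho(q)$ arrives from the front, by Definition~\ref{def:tee}(ii). Hence $C$ and $D$ lie in front, and the new edge at $u$ is a chord of one of them.

Finally, consider a transfer where $pq$ is the initial edge. The ray $\rho(u)$ leaves $\CH(P)$ and cannot end on an edge, so $u=p$. The new partner $h$ lies on the open side of $pq$, which is the front.
\end{proof}

\section{From Moves to Flips}\label{sec:flips}

In this section we assume the induction hypothesis for Theorem~\ref{thm:main}:
\begin{equation}\label{eq:IH}
\text{$\G(X)$ is connected for every even proper subset $X$ of $P$.}
\end{equation}
If such a set $X$ is matched within itself and no other edge meets $\CH(X)$, then flips on $X$ are flips on $P$. In this situation we can \emph{rematch} $X$, that is, reach any matching of $X$ by flips while all other edges stay in place.

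Let $X$ be even, and let $o$ be a point outside $\CH(X)$ that lies on no line spanned by $X$. Seen from $o$, the set $X$ lies within an angle less than $\pi$. Number it $x_1,\dots,x_{2s}$ in angular order. The \emph{fan} of $X$ around $o$ is the matching
\[
\Phi(X,o)=\{x_1x_2,\;x_3x_4,\;\dots,\;x_{2s-1}x_{2s}\}.
\]
It does not depend on the direction of the numbering.

\begin{observation}\label{obs:fan}
Let $o,x_0,x_1,\dots,x_{2s}\in P$, where $x_0,\dots,x_{2s}$ are in angular order around $o$ and lie within an angle less than $\pi$. For $j=0,2,\dots,2s$, the set
\[
N_j=\{x_0x_1,\dots,x_{j-2}x_{j-1}\}\cup\{ox_j\}\cup\{x_{j+1}x_{j+2},\dots,x_{2s-1}x_{2s}\}
\]
is a matching of these points, and $N_j$ and $N_{j+2}$ differ by a flip.
\end{observation}

\begin{proof}
The edges of $N_j$ occupy disjoint angular intervals. The flip replaces $ox_j$ and $x_{j+1}x_{j+2}$ by $x_jx_{j+1}$ and $ox_{j+2}$.
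\end{proof}

\begin{lemma}\label{lem:absorb}
At every site for an absorption, some absorption can be carried out by flips.
\end{lemma}

\begin{proof}
Rematch $P_C$ to the fan around $p$. Together with $pq$, this is the matching $N_0$ for $o=p$ and $x_0=q$. Flip it to $N_2$. The two new edges are chords of $C$, so they cross no other edge of $M$.
\end{proof}

For a transfer we may have to cross the ray $\rho(q)$ temporarily. This does no harm, since we compare signatures only before and after the whole move.

\begin{lemma}\label{lem:transfer}
At every site for a transfer, some transfer can be carried out by flips.
\end{lemma}

\begin{proof}
Put $X=P_D$, and let $W$ be the union of $C$, $D$ and the relative interior of $\rho(q)$. The only edges of $M$ that meet $W$ are those on $X$. We change only edges on $X\cup\{p,q,h,h'\}$, and every edge that we insert will have its relative interior in $W$. Such an edge cannot cross $pq$ or any edge outside this point set.

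\smallskip
\emph{Step 1: turning the edge at $h$ towards $q$.}
Let $x_0=h'$, and let $x_1,\dots,x_{2s}$ be the points of $X$ in angular order around $h$, starting from $h'$. Let $x_1,\dots,x_r$ be those that precede $q$ in this order, and let $j$ be the largest even number with $j\le r$.

For $1\le l\le r$, the point $x_l$ lies in the angle $\xi hq$, and the line $pq$ separates it from $h$. Hence $hx_l$ crosses $\rho(q)$. By the convexity of $C$ and $D$,
\begin{equation}\label{eq:inW}
\text{the relative interior of $hx_l$ lies in $W$ for $1\le l\le r$.}
\end{equation}
Rematch $X$ to the fan around $h$. Together with $hh'$, this is $N_0$ for $o=h$. Now flip successively to $N_2,N_4,\dots,N_j$. Each inserted edge is a chord of $D$ or is covered by~\eqref{eq:inW}.

\smallskip
\emph{Step 2: obtaining an empty triangle.}
We claim that we can reach the following state, with $pq$ still in place:
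\begin{quote}
$(*)$\quad The point $h$ is matched to some $y\in X\cup\{h'\}$, the other points of $X\cup\{h'\}$ are matched among themselves, and the triangle $hqy$ has no point of $P$ in its interior.
\end{quote}
Let $\Delta$ be the triangle $hqx_j$. The ray $\rho(q)$ cuts it into two triangles, which lie in the closures of $C$ and $D$. Since $P_C=\emptyset$, a point of $P$ in the interior of $\Delta$ belongs to $X$, and it lies between $x_j$ and $q$ in the angular order. If there is no such point, $(*)$ holds with $y=x_j$. Otherwise $r=j+1$, and the only such point is $z=x_{j+1}$.

In this case let $Z=\{x_{j+1},\dots,x_{2s}\}$. This set is even and is matched within itself. Its convex hull lies in $D$, strictly on the side of the line $hx_j$ opposite to $x_0,\dots,x_{j-1}$. So no other edge meets $\CH(Z)$, and we may rematch $Z$.

For each $w\in Z\setminus\{z\}$, the segment $zw$ leaves $\Delta$. It crosses neither $hx_j$ nor $hq$, the latter being a chord of $C$. Hence it crosses $qx_j$. Choose $w$ so that this crossing is nearest to $x_j$. Then the line $zw$ has $q$ and all of $Z\setminus\{z,w\}$ on one side, and $x_j$ on the other. In particular, $Z$ has a matching that contains $zw$. Rematch $Z$ to such a matching, and then replace
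\[
hx_j,\ zw\qquad\text{by}\qquad hz,\ x_jw,
\]
see Fig.~\ref{fig:tee}(b). We check that this is a flip.
\begin{itemize}
\item The edge $hz$ is covered by~\eqref{eq:inW}. Its line has $x_0,\dots,x_{j-1}$ on one side and $Z\setminus\{z,w\}$ on the other, so it crosses no edge on either set.
\item The edge $x_jw$ is a chord of $D$. The line $hx_j$ separates it from the edges on $x_0,\dots,x_{j-1}$, and the line $zw$ separates it from the edges on $Z\setminus\{z,w\}$.
\item The line $qx_j$ separates $hz$ from $x_jw$.
\end{itemize}
The triangle $hqz$ is contained in $\Delta$, so $(*)$ now holds with $y=z$.

\smallskip
\emph{Step 3: the last flip.}
In state $(*)$, replace $pq$ and $hy$ by $ph$ and $qy$, see Fig.~\ref{fig:tee}(c). The edge $ph$ is a chord of $C$, whereas $qy$ and the edges on $(X\cup\{h'\})\setminus\{y\}$ are chords of $D$. So nothing crosses $ph$. If one of the latter edges crossed $qy$, it would enter the empty triangle $hqy$ and would have to leave it through $hy$ or $hq$. This is impossible, because $hy$ was an edge of the matching and $hq$ is a chord of $C$. Thus we have a flip, and the result is a transfer.
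\end{proof}

\section{Summary of the Proof of Theorem~\ref{thm:main}}\label{sec:summary}

We use induction on $n$. For $n\le1$ there is only one matching. Let $n\ge2$ and assume~\eqref{eq:IH}.

In any component of $\G(P)$, choose a matching $M$ of largest signature. If $e^*\notin M$, then Lemma~\ref{lem:site} provides a site. By Lemmas~\ref{lem:absorb} and~\ref{lem:transfer}, some move at this site stays in the component, and by Lemma~\ref{lem:increase} it increases the signature. This contradicts the choice of $M$. Hence every component has a matching that contains $e^*$.

Since $e^*$ is a hull edge, it is disjoint from the convex hull of the other $2n-2$ points. By~\eqref{eq:IH}, all matchings that contain $e^*$ lie in one component. Therefore $\G(P)$ is connected.\qed

\section{Miscellaneous}\label{sec:misc}

\subsection{Random matchings}

The \emph{flip walk} picks two edges of the current matching and one of the three pairings of their endpoints, uniformly at random. It adopts this pairing if no crossing arises, and stays where it is otherwise.

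\begin{corollary}
For $n\ge 2$ and every starting matching, the distribution of the flip walk converges to the uniform distribution on the matchings of $P$.
\end{corollary}

\begin{proof}
The transition matrix is symmetric and has a positive diagonal. By Theorem~\ref{thm:main} it is irreducible.
\end{proof}

\subsection{Colored points}\label{sec:colors}

Suppose that $n$ points are red, $n$ are blue, and each edge must join the two colors. In the terminology of~\cite{AMR}, a \emph{chromatic cut} is a line crossing two edges whose red ends lie on different sides of it. Theorems~1--3 of~\cite{AMR} show that a red--blue matching without a chromatic cut is the only red--blue matching of its points if both colors occur on the convex hull, and that there are at least two others if only one color occurs. Matchings of the second kind are called \emph{circular}.

Any two edges of a circular matching form a matching of the first kind, so they cannot be flipped. A circular matching is therefore an isolated vertex in a red--blue flip graph with at least three vertices. This happens already for three edges that point away from a common center at angles of $120^\circ$, with the red ends outside.

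\section{Algorithms}\label{sec:algo}

We prove Theorem~\ref{thm:enum} by the reverse search method of Avis and Fukuda~\cite{AF}. It requires a rule that looks only at the current matching and, when repeated, leads to a fixed matching. We allow this rule to change three edges, so that a transfer becomes a single step.

Property~\eqref{eq:generic} can be established in polynomial time. Treat the points one by one. Each has to avoid polynomially many lines determined by its predecessors, and a suitable position is found in a fine grid near its original position.

\begin{lemma}\label{lem:fanpath}
A flip path between two given fans $\Phi(Y,o)$ and $\Phi(Y,o')$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
We may assume $|Y|\ge4$. Consider the arrangement of the lines spanned by $Y$. Its two-dimensional faces outside $\CH(Y)$ form a connected adjacency graph of polynomial size. The angular order of $Y$ is the same for all centers in one face. Passing to an adjacent face swaps two consecutive points, which changes the fan by at most one flip. Take a path from the face of $o$ to the face of $o'$, and remove closed subwalks from the resulting sequence of fans.
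\end{proof}

\begin{lemma}\label{lem:step}
There is a polynomial-time procedure $\Step(Y,o,M)$ with the following property. Given an even set $Y\subseteq P$, a fan $\Phi(Y,o)$ and a matching $M\ne\Phi(Y,o)$ of $Y$, it replaces at most three edges of $M$ and returns a matching of $Y$. Repeated application leads to $\Phi(Y,o)$.
\end{lemma}

\begin{proof}
We apply Sections~\ref{sec:rays}--\ref{sec:moves} to $Y$, taking for $u$ its lexicographically smallest point. Let $Y'$ be $Y$ without the endpoints of $e^*$, and let $R=\{e^*\}\cup\Phi(Y',u)$. This is a fan of $Y$, around a center close to $u$ from which $u$ is seen last in counterclockwise order. Let $\Pi$ be the path from $R$ to $\Phi(Y,o)$ given by Lemma~\ref{lem:fanpath}. It depends only on $Y$ and $o$. The procedure uses the first of the following cases that applies.

\begin{enumerate}
\item If $M$ lies on $\Pi$, return its successor on $\Pi$.
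\item If $e^*\in M$, keep $e^*$ and apply $\Step$ to the rest, with target $\Phi(Y',u)$.
\item Otherwise, choose a site by a fixed rule that depends only on $Y$ and the exploration of $M$. Put $(X,c)=(P_C,p)$ for an absorption and $(X,c)=(P_D,q)$ for a transfer. If the edges on $X$ differ from $\Phi(X,c)$, apply $\Step$ to them with this target and keep all other edges. If they form this fan, make a move as follows.
\end{enumerate}

For an absorption, make the single flip in the proof of Lemma~\ref{lem:absorb}. For a transfer, sort $X\cup\{h'\}$ around $q$. Let $x_1,\dots,x_{2s}$ be the points of $X$ in this order, and suppose that $r$ of them precede $h'$. If $r$ is even, replace $pq,hh'$ by $ph,qh'$. If $r$ is odd, replace $pq,hh',x_rx_{r+1}$ by $ph,qx_r,h'x_{r+1}$. In both cases the edges on $X\cup\{q,h'\}$ occupy disjoint angular intervals around $q$, so this is a transfer.

Each call takes polynomial time apart from at most one recursive call on a smaller set. Hence the total time is polynomial.

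We prove the last assertion by induction on $|Y|$. Once the matching is on $\Pi$, it follows $\Pi$ to the target. Suppose that it never gets there. In case~3, the changes on $X$ leave the exploration unchanged, by Lemma~\ref{lem:progress}(a), and so the same site is chosen each time. By induction the move is eventually made, and the signature increases. This can happen only finitely often, so we arrive at case~2. By induction again we then reach $R$, which lies on $\Pi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enum}]
Fix a fan $\Phi(P,o)$, and call $\Step(P,o,M)$ the \emph{parent} of $M$. By Lemma~\ref{lem:step} this defines a tree on all matchings, rooted at the fan. The children of $M$ are among the $O(n^3)$ matchings that differ from it in at most three edges. We find them, in a fixed order, by computing the parent of each candidate. Thus the parent, the first child and the next sibling of a node are computable in polynomial time, and a depth-first traversal needs no stack.

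To bound the delay we use alternating output, as in~\cite{NU}. A node of even depth is reported when it is first entered, and a node of odd depth when it is finally left. At most three tree edges are traversed between consecutive outputs. Only the current matching and the parity of its depth have to be stored, together with the direction of the traversal.
\end{proof}

\section{Open Questions}\label{sec:open}

Our proof gives no polynomial bound on the diameter of $\G(P)$. When a ray becomes longer, all progress recorded by later rays may be lost, and we obtain only the bound $2^{O(n)}$ that follows from the number of matchings~\cite{SW}. Is the diameter polynomial? Is it even linear, as in convex position?

The flip walk converges on every point set in general position. On which point sets does it mix in polynomial time?

Finally, is there a geometric description of the red--blue point sets whose flip graph is connected, in the spirit of the description in~\cite{AMR} of those with a unique matching?

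\begin{thebibliography}{99}

\bibitem{ABHPV}
O.~Aichholzer, L.~Barba, T.~Hackl, A.~Pilz, and B.~Vogtenhuber.
Linear transformation distance for bichromatic matchings.
\emph{Comput. Geom.}, 68:77--88, 2018.

\bibitem{Compatible}
O.~Aichholzer, S.~Bereg, A.~Dumitrescu, A.~Garc\'{\i}a, C.~Huemer, F.~Hurtado, M.~Kano, A.~M\'arquez, D.~Rappaport, S.~Smorodinsky, D.~Souvaine, J.~Urrutia, and D.~R. Wood.
Compatible geometric matchings.
\emph{Comput. Geom.}, 42:617--626, 2009.

\bibitem{ABPS}
O.~Aichholzer, A.~Br\"otzner, D.~Perz, and P.~Schnider.
Flips in odd matchings.
\emph{Comput. Geom.}, 2025.

\bibitem{ABLS}
G.~Aloupis, L.~Barba, S.~Langerman, and D.~L. Souvaine.
Bichromatic compatible matchings.
\emph{Comput. Geom.}, 48:622--633, 2015.

\bibitem{AMR}
A.~Asinowski, T.~Miltzow, and G.~Rote.
Quasi-parallel segments and characterization of unique bichromatic matchings.
arXiv:1302.4400, 2013.

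\bibitem{AF}
D.~Avis and K.~Fukuda.
Reverse search for enumeration.
\emph{Discrete Appl. Math.}, 65:21--46, 1996.

\bibitem{BMPT}
C.~Binucci, F.~Montecchiani, D.~Perz, and A.~Tappini.
Flipping matchings is hard.
arXiv:2503.02842, 2025.

\bibitem{Dorfer}
J.~Dorfer.
Higher hardness results for the reconfiguration of odd matchings.
arXiv:2602.09573, 2026.

\bibitem{Haxell}
P.~E. Haxell.
A condition for matchability in hypergraphs.
\emph{Graphs Combin.}, 11:245--248, 1995.

\bibitem{HHN}
C.~Hernando, F.~Hurtado, and M.~Noy.
Graphs of non-crossing perfect matchings.
\emph{Graphs Combin.}, 18:517--532, 2002.

\bibitem{HHNR}
M.~E. Houle, F.~Hurtado, M.~Noy, and E.~Rivera-Campo.
Graphs of triangulations and perfect matchings.
\emph{Graphs Combin.}, 21:325--331, 2005.

\bibitem{IST}
M.~Ishaque, D.~L. Souvaine, and Cs.~D. T\'oth.
Disjoint compatible geometric matchings.
\emph{Discrete Comput. Geom.}, 49:89--131, 2013.

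\bibitem{NU}
S.~Nakano and T.~Uno.
Constant time generation of trees with specified diameter.
In \emph{Proc. WG 2004}, LNCS 3353, pages 33--45. Springer, 2004.

\bibitem{SW}
M.~Sharir and E.~Welzl.
On the number of crossing-free matchings, cycles, and partitions.
\emph{SIAM J. Comput.}, 36:695--720, 2006.

\bibitem{Wettstein}
M.~Wettstein.
Counting and enumerating crossing-free geometric graphs.
arXiv:1604.05350, 2016.

\end{thebibliography}

\end{document}
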